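\documentclass[11pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mk}{\mathbf{m}}
\newcommand{\p}{\partial}
\newcommand{\cle}{\lesssim}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Friedmann Dust as a Limit of Vacuum Black Hole Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

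\begin{document}

\begin{abstract}
We construct solutions of the Einstein vacuum equations which contain a cubic lattice of black holes, of spacing $\e$ and mass $\e^3$, and which converge as $\e\to0$ to a prescribed spatially flat Friedmann universe filled with dust. The cosmological constant is arbitrary and may vanish. The convergence holds on any compact interval of cosmic time, and each black hole has the Schwarzschild space-time as its scaled point-particle limit. This establishes, for flat universes, the picture proposed by Lindquist and Wheeler in 1957.
\end{abstract}
\maketitle

\section{The subject of this paper}

\subsection{The motivation}
The dust of cosmology stands for a large number of small bodies with empty space between them. General relativity has no point masses, and the nearest substitute is a small black hole. Lindquist and Wheeler \cite{LW} proposed that a vacuum space-time containing a regular lattice of black holes evolves, on large scales, like a Friedmann universe filled with dust. Such lattices have become a standard test case for the averaging problem in cosmology \cite{review}. To our knowledge the proposal has not been proved on any interval of time independent of the number of holes. In this paper we prove it for cubic lattices, on every compact interval.

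\subsection{The background on point particles and lattices}
Gralla and Wald \cite{GW} describe a point particle by a family of space-times with two limits, one seen from far away and one seen at the scale of the body. Stavrov Allen \cite{SA} constructed initial data with such limits and raised the question of constructing the space-times. Hintz localized the construction of data \cite{HID}. He then answered the question by gluing a small subextremal Kerr black hole along a timelike geodesic \cite{H3}. In these results the inserted mass tends to zero, and the limit is again vacuum. For a positive cosmological constant there are also vacuum solutions with several black holes near the conformal boundary \cite{HdS} and in static equilibrium \cite{Oz,LR,static}.

In a lattice the mass per unit volume stays fixed, so the holes must produce the curvature of the limit. The exact models of Einstein and Straus \cite{ES} still have dust between the holes. In vacuum, Korzy\'nski \cite{Ko} proved that time-symmetric data with many black holes converge to Friedmann data; this concerns a single instant. The evidence about the evolution comes from numerical simulations \cite{YON,BK} and from formal expansions \cite{BL,SC}.

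\subsection{The main example}
A flat Friedmann universe with cosmological constant $\Lambda$ and dust of density $A^{-3}$ is given by
\begin{equation}\label{friedmann}
g_F=-dT^2+A(T)^2dX^2,\qquad 3\frac{A'^2}{A^2}=\Lambda+\frac{8\pi}{A^3},\qquad 2AA''+A'^2=\Lambda A^2.
\end{equation}
For $\Lambda=0$ this is the Einstein--de Sitter universe $A=(6\pi T^2)^{1/3}$. Replacing $(A(T),\Lambda)$ by $(\lambda^{2/3}A(T/\lambda),\lambda^{-2}\Lambda)$ only changes the unit of length. So on a given compact interval we may assume $A>1$.

McVittie \cite{McV} inserted one mass $m$ into such a universe by setting
$$-\Big(\frac{2-\psi}{\psi}\Big)^2dT^2+A^2\psi^4dX^2,\qquad \psi=1+\frac{m}{2A|X|}.$$
Now replace $m/|X|$ by the periodic potential of masses $m=\e^3$ placed on the lattice $\e\Z^3$. The Laplacian of this potential is constant between the masses, and the constant cancels the density of the dust to leading order. The result is an approximate vacuum solution with three length scales: $\e^3$, $\e$ and $1$. We show that an exact solution stays close to it for a time of order one. In that time light crosses about $\e^{-1}$ cells, and each hole lives through about $\e^{-3}$ of its own dynamical times.

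\subsection{The results}
Let $d(X)$ be the Euclidean distance from $X$ to $\e\Z^3$. Let $\hat g_a$ be the Schwarzschild metric of mass one, written in the coordinates \eqref{schw} below. These coordinates cross the future horizon at $r=2$.

\begin{thm}\label{MAIN}
Let $\Lambda\in\R$ and $\ell\in\mathbb N$. Let $A>1$ solve \eqref{friedmann} on a neighborhood of a compact interval $I$. There are $r_0\in(1,2)$ and $C,\e_0>0$ such that for each $\e\in(0,\e_0)$ there is a smooth $\e\Z^3$-periodic solution $g_\e$ of the vacuum equations
$$\Ric(g_\e)=\Lambda g_\e\qquad\text{on}\quad I\times M_\e,\qquad M_\e=\{X\in\R^3\ |\ d(X)\ge r_0\e^3\},$$
with the following properties.
\begin{enumerate}
\item The slices $\{T\}\times M_\e$ are spacelike, and the first one is a Cauchy hypersurface. Each component of $I\times\p M_\e$ is spacelike and is foliated by future trapped spheres.
\item {\bf The ordinary limit.} For $j+|\beta|\le\ell$ we have
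$$\big|\p_T^j\p_X^\beta(g_\e-g_F)\big|\le C\,\e^3\,d^{-1-|\beta|}\qquad\text{on}\quad I\times M_\e.$$
\item {\bf The scaled limit.} Let $T_0\in I$ and $X_0\in\e\Z^3$. In the coordinates $(t,x)=\e^{-3}(T-T_0,X-X_0)$, on each compact set,
$$\big\|\e^{-6}g_\e-\hat g_{A(T_0)}\big\|_{C^\ell}=O(\e^2),$$
uniformly in $T_0$.
\end{enumerate}
\end{thm}

For $\e=1/n$ we obtain vacuum space-times on a fixed torus with $n^3$ black holes. They differ from $g_F$ by $O(\e^2)$ at distances of order $\e$ from the holes. Integrating the estimate in (2) shows that $g_\e-g_F$ tends to zero in $W^{1,p}$ for every $p<2$ and is bounded in $W^{1,2}$. The limit has the stress-energy tensor of massive dust. In contrast, the limits of vacuum metrics studied by Burnett \cite{Bu} and by Green and Wald \cite{GrW} have trace-free stress-energy tensors. Their hypothesis of uniform convergence fails here at the holes.

The theorem concerns specially prepared data and uses the symmetry of the cube. We do not treat curved or inhomogeneous dust solutions, nor infinite time intervals.

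\subsection{The gluing method}
As in \cite{H3}, we first solve the equations very accurately and then correct the result.
\begin{itemize}
\item {\bf The approximate space-time.} We join the periodic McVittie metric to Schwarzschild coordinates which cross the horizon.
\item {\bf Exponential accuracy.} We let time range over a complex rhombus. There the wave equation between the holes can be solved with elliptic estimates. Near a hole the time derivatives are small by Cauchy's estimate, and we solve a stationary equation. This equation becomes elliptic on a complex contour around the horizon. One round of corrections halves the error and shrinks the rhombus by $O(\e^3)$, so the error can be reduced to $\exp(-c\e^{-3})$. Iterations of this type go back to Neishtadt \cite{Ne} in the theory of averaging.
\item {\bf The constraints.} We solve them exactly on the first slice, at the cost of a factor $\exp(C\e^{-2})$.
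\item {\bf The evolution.} We show that perturbations grow more slowly than $\exp(\lambda T\e^{-3})$ for every $\lambda>0$. The exponential accuracy absorbs this growth, so no decay estimate is needed.
\end{itemize}
Apart from standard theory, the only result we import is the mode analysis of the Schwarzschild metric by H\"afner, Hintz and Vasy, stated as Theorem \ref{HHV}.

\subsection{The organization of the paper}
After {\sc A List of Notational Conventions} we build {\sc The Approximate Space-time}. The section {\sc Weighted Function Spaces} contains the linear theory. The remaining three steps above are carried out in {\sc Repairing the Field Equations}, {\sc Repairing the Constraints} and {\sc The Evolution Equations}. The last of these ends with the proof of the limit properties. An appendix treats null geodesics.

\section{A List of Notational Conventions}
\begin{itemize}
\item We set $L=\e^{-2}$. The symbols $\cle$ and $O(\cdot)$ hide constants which may depend on $A,\Lambda,I,\ell$. They do not depend on $L$, or on the parameters $\tau,R,\sigma$ introduced later. We always take $L$ large.
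\item We fix $k=\ell+6$ and $s=k+\frac52$.
\item We write $x=r\omega$ with $\omega\in S^2$. On the torus $\T=\R^3/L\Z^3$, $r$ is the distance to the origin and $\langle x\rangle=1+r$. A bar denotes the mean over $\T$.
\item Tensors are identified with their Cartesian components. Greek indices run from $0$ to $3$, and Latin indices from $1$ to $3$.
\item A tensor is \emph{cubic} if it is invariant under the $48$ symmetries of the cube. All constructions before Section \ref{constraints} preserve this property.
\item We fix a smooth non-increasing function $\chi$ which is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. We put $\chi_R=\chi(r/R)$ and $\zeta=1-\chi_4$.
\item We write $\Box=\nabla^\mu\nabla_\mu$, and $\Delta_Lh=\Box h+2\,\mathrm{Riem}\cdot h$ for the Lichnerowicz operator of a Ricci-flat metric. The Euclidean Laplacian is $\Delta$.
\end{itemize}

\section{The Approximate Space-time}

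\subsection{Scaling}
Put $(t,x)=\e^{-3}(T,X)$ and multiply the metric by $\e^{-6}$. The holes now have mass one and spacing $L$, and the time interval has length of order $L^{3/2}$. The equation to be solved on $\T$, outside one hole, is
$$E(g):=\Ein(g)+\Lambda L^{-3}g=0.$$
The Friedmann metric becomes $g_F=-dt^2+a_0^2dx^2$, where $a_0(t)=A(L^{-3/2}t)$. A dot denotes $\p_t$. We let $a_*$ bound $A$ from above on a neighborhood of $I$.

\subsection{The Schwarzschild metrics}
For a constant $a\in[1,a_*]$ define
\begin{gather}
\varrho=\chi_{20}\,r+(1-\chi_{20})\Big(ar+1+\frac1{4ar}\Big),\qquad V=1-\frac2\varrho,\qquad \vartheta=\frac{2\chi_{10}}{r-2},\notag\\
\hat g_a=-V(dt-\vartheta\,dr)^2+V^{-1}d\varrho^2+\varrho^2d\omega^2.\label{schw}
\end{gather}
Since $\p_r\varrho>0$, this is the Schwarzschild metric of mass one. The slices of constant $t$ are spacelike. For $r\le10$ we have
$$\hat g_a=-dt^2+dx^2+\tfrac2r(dt+dr)^2,$$
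which is regular at $r=2$. The metric does not depend on $a$ for $r\le20$. For $r\ge40$ it is the isotropic form, with isotropic radius $ar$.

The advanced time $v$ satisfies $dv=dt-\vartheta\,dr+V^{-1}d\varrho$, and
$$\hat g_a=-Vdv^2+2\,dv\,d\varrho+\varrho^2d\omega^2.$$
A change of mass gives the solution $h_M=2\varrho^{-1}dv^2$ of the linearized equations. All these formulas extend holomorphically to complex $a$ near $[1,a_*]$.

\subsection{Combining the metrics}
Let $W$ solve $\Delta W=-4\pi\delta_0+4\pi L^{-3}$ on $\T$, normalized so that $W_0=W-1/r$ vanishes at the origin. Scaling and evenness give $|\p^\beta W_0|\cle L^{-3}r^{2-|\beta|}$ near the fundamental cube. For a function $a(t)$ put
$$U=\frac1r+(1-\chi_{40})W_0,\qquad \psi=1+\frac U{2a},\qquad n=\frac{2-\psi}{\psi},$$
and define
$$g[a]=\begin{cases}\hat g_{a(t)}&\text{for }r\le40,\\ -n^2dt^2+a^2\psi^4dx^2&\text{for }r\ge40.\end{cases}$$
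With $H=\dot a/a$ we also set
\begin{gather*}
\rho[a]=3H^2-\Lambda L^{-3}-8\pi(aL)^{-3},\qquad p[a]=\Lambda L^{-3}-2\dot H-3H^2,\\
\mathcal H[a]=\rho[a]\,dt^2+p[a]\,a^2dx^2.
\end{gather*}
Then $\mathcal H[a_0]=0$, and for every $a$ we have
\begin{equation}\label{conserv}
\p_t(a^3\rho[a])+3a^2\dot a\,p[a]=0.
\end{equation}

\begin{lem}\label{residual}
Suppose that $a$ is near $[1,a_*]$ and that $|\dot a|^2+|\ddot a|\cle L^{-3}$. Then
$$E(g[a])=\mathcal H[a]+O(L^{-3}r^{-1}),$$
and each spatial derivative of the remainder gains a factor $r^{-1}$.
\end{lem}

\begin{proof}
For $r\le20$ the metric is Ricci-flat.

For $20\le r\le40$ it has the form $-N^2dt^2+B^2dr^2+\varrho^2d\omega^2$ with $N^2=V$ and $B=\varrho_r/N$. It is Ricci-flat when $a$ is constant. Time derivatives enter the diagonal Ricci components only through $\ddot a$ and $\dot a^2$. The remaining component is
$$\Ric_{tr}=-\frac2\varrho\Big(\varrho_{tr}-\varrho_t\frac{N_r}N-\varrho_r\frac{B_t}B\Big),$$
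and it vanishes because $N$ is a function of $\varrho$.

For $r\ge40$ we have $\p_t(a^2\psi^4)=2nHa^2\psi^4$. So the slices are umbilic with constant mean curvature, and
$$\Ein(g[a])=\Ein_0+3H^2n^2dt^2-(2\dot H/n+3H^2)a^2\psi^4dx^2.$$
Here $\Ein_0$ is the Einstein tensor computed with $a$ frozen. It has the form
$$\Ein_0=-2a^{-3}\Delta U\,dt^2+\mathcal Q(U),$$
where $\mathcal Q(U)$ consists of terms $U\p^2U$ and $\p U\p U$ with coefficients analytic in $U$. The Schwarzschild metric is vacuum, so $\mathcal Q(1/r)=0$. The bounds on $W_0$ therefore give $\mathcal Q(U)=O(L^{-3}r^{-1})$. Finally $n$ and $\psi$ are $1+O(r^{-1})$, while $\Delta U$ is $O(L^{-3})$ and equals $4\pi L^{-3}$ for $r\ge80$.
\end{proof}

\section{Weighted Function Spaces}

\subsection{H\"older spaces with a complex radius}
Let $b$ be a smooth even function which is small in $C^1$, non-increasing on $[0,\infty)$, and positive exactly on $(-1,1)$. Put
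$$\mathcal D=\{2+(y+i\beta)^2\ |\ y\in\R,\ |\beta|\le b(y)\},\qquad r_0=2-\tfrac12b(0)^2.$$
The set $\mathcal D$ is the ray $[3,\infty)$ together with a closed, simply connected drop around $r=2$. The interior of the drop contains $[r_0,3)$. The \emph{contour} $r(y)=2+(y+ib(y))^2$ comes in along the ray, runs once around the drop, and leaves along the ray.

\begin{defn}
Consider functions $u$ on $\mathcal D\times S^2$ which are holomorphic in $r$ inside the drop and whose derivatives of order less than $s$ are continuous on $\mathcal D\times S^2$. The space $C^s_\nu$ consists of those for which
$$\|u\|_{s,\nu}=\|u(r(y),\omega)\|_{C^s([-2,2]\times S^2)}+\sup_{|x|\ge4}|x|^\nu\big\|u\big(x+\tfrac18|x|\,\cdot\big)\big\|_{C^s(B_1)}$$
is finite. The same definition applies to other non-integer orders.
\end{defn}

On the torus with a hole we restrict $x$ to the fundamental cube. For functions on the whole torus we drop the first term, allow all $x$, and replace $|x|$ by $\langle x\rangle$. Multiplication by $\zeta$ passes between these two settings.

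By the maximum principle, the norm controls the derivatives of order less than $s$ throughout the drop. So these are Banach spaces. Weights add under products, and $\p_i$ maps $C^{s+1}_\nu$ to $C^s_{\nu+1}$. On the torus, $\|u\|_{s,\nu+\nu'}\cle L^{\nu'}\|u\|_{s,\nu}$ for $\nu'\ge0$.

\subsection{The stationary equations near a hole}\label{inner}
In this subsection we work on $\mathcal D\times S^2$ with the metric $\hat g_a$, and operators act on tensors independent of $t$. We use the following result of H\"afner, Hintz and Vasy \cite[Theorem 7.1 and Proposition 9.1]{HHV}; see also \cite{AHW}.

\begin{thm}\label{HHV}
Consider the Schwarzschild space-time, continued across the future horizon.
\begin{enumerate}
\item Consider smooth stationary solutions which decay like some positive power of $1/r$, with each derivative gaining a factor $1/r$. For $\Box$ on one-forms they form a space of dimension $1$. For $\Delta_L$ they form a space of dimension $7$.
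\item The operator $\Delta_L$ has no non-zero smooth outgoing solution of the form $e^{zt}h(x)$ with $\Re z>0$.
\end{enumerate}
\end{thm}

\begin{lem}\label{scalar}
For real $a$, the scalar operator $\Box:C^{s+2}_{\nu}\to C^s_{\nu+2}$ is an isomorphism when $\nu=\frac12$. When $\nu=\frac32$ it is an isomorphism between the subspaces of functions with zero mean on every sphere. The same holds with $s-1$ in place of $s$.
\end{lem}

\begin{proof}
We have $\varrho^2\Box=\p_\varrho\,\varrho(\varrho-2)\p_\varrho+\Delta_{S^2}$. Along the part of the contour surrounding the drop, the principal part is
$$\tfrac14r(1+ib')^{-2}\p_y^2+\Delta_{S^2}.$$
This is strongly elliptic because $b$ is small in $C^1$. We combine Schauder estimates with the standard estimates at infinity for non-integer weights \cite{Ba}. They bound $\|u\|_{s+2,\nu}$ by $\|\Box u\|_{s,\nu+2}$ plus the supremum of $|u|$ over a compact part of the contour.

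On spherical harmonics of degree $l$, the homogeneous solutions are the Legendre functions $P_l(\varrho-1)$ and $Q_l(\varrho-1)$. The first does not decay, and the second is singular at $\varrho=2$. So $\Box$ is injective, and the usual compactness argument gives $\|u\|_{s+2,\nu}\cle\|\Box u\|_{s,\nu+2}$.

For a source $f$ of degree $l$, a solution on $\varrho>2$ is
$$u=-Q_l\int_2^\varrho P_l\,f\varrho^2d\varrho-P_l\int_\varrho^\infty Q_l\,f\varrho^2d\varrho.$$
It is $O(\varrho^{-\nu})$ if $\nu<l+1$. It is bounded at $\varrho=2$, so it differs from a power series solution there by a multiple of $P_l$. It therefore extends holomorphically to the drop, and the differential equation shows that it lies in $C^{s+2}_\nu$.

For general $f$, average over $SO(3)$ against a polynomial approximate identity. This gives finite sums of harmonics which are bounded in norm and converge locally uniformly to $f$. The estimate lets us pass to the limit.
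\end{proof}

Let $G_a$ denote the linearized Einstein operator of $\hat g_a$ on stationary tensors.

\begin{prop}\label{innersolve}
There are a complex neighborhood $\A$ of $[1,a_*]$ and uniformly bounded operators $S_a:C^s_{5/2}\to C^{s+2}_{1/2}$ on cubic symmetric tensors, holomorphic in $a\in\A$, such that
$$\|G_aS_af-f\|_{s,5/2}\cle\|\div f\|_{s-1,7/2}.$$
\end{prop}

\begin{proof}
Put $e=f-\frac12(\tr f)\hat g_a$ and $\Upsilon(h)=\div h-\frac12d\tr h$, so that $\Upsilon(e)=\div f$. The linearized Ricci operator satisfies
$$\Ric'h=-\tfrac12\Delta_Lh+\nabla_{(\mu}\Upsilon(h)_{\nu)},\qquad\Upsilon(\Ric'h)=0.$$
It suffices to estimate $\Ric'h-e$. We treat the average of $e$ over $SO(3)$ and the remainder separately.

{\sc The case of zero average.} The rotations of the cube fix no non-zero vector in the representations of $SO(3)$ of degrees $1$, $2$ and $3$. So a cubic one-form or two-tensor with zero average involves only degrees $l\ge4$. In particular its components have zero mean on each sphere.

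Let $a$ be real. On such tensors consider
$$\Delta_L:C^{s+2}_{1/2}\to C^s_{5/2},\qquad \Box:C^{s+1}_{3/2}\to C^{s-1}_{7/2},$$
the second acting on one-forms. Each differs from the scalar operator by terms $O(r^{-2})\p+O(r^{-3})$, which are compact. By Lemma \ref{scalar} both have index zero. A non-zero element of either kernel would have a non-zero component of some degree $l\ge4$. Its rotations would span at least nine dimensions, contradicting Theorem \ref{HHV}. So both operators are invertible, and they remain so for complex $a$ near $[1,a_*]$.

Put $h=-2\Delta_L^{-1}e$. Then $\Ric'h-e=\nabla_{(\mu}\Upsilon(h)_{\nu)}$. Applying $\Upsilon$ gives $\Box\Upsilon(h)=-2\div f$, and the estimate follows.

{\sc The spherically symmetric case.} Let primes denote $\p_\varrho$. The metric $-\widetilde Vdv^2+2\,dv\,d\varrho+\tilde\varrho^2d\omega^2$ has
$$\Ric_{\varrho\varrho}=-2\tilde\varrho''/\tilde\varrho,\qquad \Ric_{v\varrho}=-\tfrac12\widetilde V''-\widetilde V'\tilde\varrho'/\tilde\varrho.$$
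So $h=-h_1dv^2+2\varrho h_2\,d\omega^2$ reproduces these two components of $e$ provided
$$h_2''=-\tfrac12\varrho\,e_{\varrho\varrho},\qquad(\varrho^2h_1')'=-2\varrho^2e_{v\varrho}-4(h_2/\varrho)'.$$
Integrate the first equation from infinity and then from $\varrho=2$. Integrate the second from $\varrho=2$ and then from infinity. This gives $\|h\|_{s+2,1/2}\cle\|e\|_{s,5/2}$.

The remainder has the form $e-\Ric'h=e_1dv^2+e_2\,d\omega^2$. Applying $\Upsilon$ yields
$$\div f=\varrho^{-2}\big((\varrho^2e_1)'dv-e_2'\,d\varrho\big).$$
Both $\varrho^2e_1$ and $e_2$ vanish at infinity, so one more integration gives the estimate. All these formulas are holomorphic in $a$.
\end{proof}

\subsection{Complex time}
Let $\eta$ be the conformal time, defined by $dt=a_0\,d\eta$. Choose its origin so that $I$ corresponds to $|\eta|\le\tau_0L^{3/2}$, and fix $\tau_2>\tau_1>\tau_0$ close to $\tau_0$. For $\tau_1L^{3/2}\le\tau\le\tau_2L^{3/2}$ put
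$$\Omega_\tau=\{\eta\in\mathbb C\ |\ |\Re\eta|+\theta^{-1}|\Im\eta|<\tau\}.$$
The function $A$ is analytic. We fix $\theta>0$ so small that $a_0$ is holomorphic on these rhombi, with values in a fixed compact subset of $\A$. On holomorphic functions of $\eta$, the symbol $\p_t$ means $a_0^{-1}\p_\eta$.

\begin{defn}
For tensors and scalars holomorphic on $\Omega_\tau$ we set
\begin{gather*}
\|h\|_{\X_\nu}=\sup_{\Omega_\tau}\sum_{j=0}^2\|\p_t^jh\|_{s+2-j,\nu+j},\qquad \|f\|_{\Y_\nu}=\sup_{\Omega_\tau}\|f\|_{s,\nu+2},\\
\|\alpha\|_*=\sup_{\Omega_\tau}\big(|\alpha|+L^{3/2}|\dot\alpha|+L^3|\ddot\alpha|\big).
\end{gather*}
\end{defn}

The Einstein tensor is a sum of terms $\p^2g$ and $\p g\,\p g$, with coefficients polynomial in $g$ and $g^{-1}$. Suppose two metrics and their inverses are bounded in $\X_0$. Then the linearization $E'(g):\X_\nu\to\Y_\nu$ is bounded, and
\begin{equation}\label{product}
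\|(E'(g)-E'(\tilde g))h\|_{\Y_{\nu+\nu'}}\cle\|g-\tilde g\|_{\X_{\nu'}}\|h\|_{\X_\nu}\qquad(\nu,\nu'\ge0).
\end{equation}
We call $u$ \emph{real} if conjugating $\eta$ and $r$ conjugates the value of $u$. This symmetry preserves the norms. The linear problems below have real coefficients and data, so we always replace a solution by its real part.

\subsection{The flat equations on the torus}
\begin{lem}\label{divsolve}
If $J$ has zero mean on $\T$, then $\|\nabla\Delta^{-1}J\|_{s,11/4}\cle\|J\|_{s,15/4}$.
\end{lem}

\begin{proof}
The kernel of $\nabla\Delta^{-1}$ is a multiple of $\nabla W(x-y)$, and $|\nabla^jW|\cle r^{-1-j}$. For $|x|\ge2$ we may subtract $\nabla W(x)$ from the kernel. The difference is $O(|y||x|^{-3})$ on $|y|\le|x|/2$. Integrating over this ball and over its complement gives $O(|x|^{-11/4})$ in both cases. For $|x|\le2$ the bound is immediate. Interior Schauder estimates control the derivatives.
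\end{proof}

Let $G_\mk$ be the linearized Einstein operator of $\mk=-d\eta^2+dx^2$. In the next proposition the index $0$ refers to $\eta$, and indices are raised with $\mk$.

\begin{prop}\label{outersolve}
Let $\Theta_{\mu\nu}\in\Y_{1/4}$ be a tensor on $\Omega_\tau\times\T$, not necessarily symmetric, with zero mean and with $\p^\mu\Theta_{\mu\nu}=0$. There is a symmetric tensor $h$ such that
$$\|h\|_{\X_{1/4}}\cle\|\Theta\|_{\Y_{1/4}},\qquad\|G_\mk h-\Theta^{\mathrm{sym}}\|_{\Y_{3/4}}\cle\|\Theta^{\mathrm{anti}}\|_{\Y_{3/4}}.$$
\end{prop}

\begin{proof}
{\sc A dyadic form of the norms.} Let $\Pi_j$, $j\in\Z$, be the homogeneous Littlewood--Paley projections of $\R^3$, acting on periodic functions. They vanish unless $2^j\gtrsim L^{-1}$. For $u$ of zero mean and $0<\nu<3$, the norm $\|u\|_{s,\nu}$ is equivalent, uniformly in $L$, to
\begin{equation}\label{dyadic}
\sup_{j,x}\ 2^{-j\nu}(1+2^j\langle x\rangle)^{\nu+s}\,|\Pi_ju(x)|.
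\end{equation}
The same holds for the other non-integer orders. This is the familiar 2-microlocal description of weighted H\"older spaces, and we recall the proof.

If $2^j\langle x\rangle\le1$, integrating the kernel of $\Pi_j$ against $\langle y\rangle^{-\nu}$ gives $O(2^{j\nu})$, because $\nu<3$. Otherwise cut $u$ off to a ball of radius $\langle x\rangle/8$ around $x$. Taylor's formula and the vanishing moments of the kernel handle the inner part. The rapid decay of the kernel handles the outer part.

For the converse, note that the weight in \eqref{dyadic} changes between $x$ and $y$ by at most a power of $1+2^j|x-y|$. So the bound on $\Pi_ju$ is preserved by convolution with Schwartz kernels at scale $2^{-j}$. In particular each derivative of $\Pi_ju$ costs a factor $2^j$. It remains to sum geometric series, using $\nu>0$ for the terms with $2^j\langle x\rangle\le1$.

{\sc The wave equation.} Let $D=\sqrt{-\Delta}$. Integrating along segments from the lower and upper vertices of the rhombus, define
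$$u_\pm(\eta)=\int_{\mp i\theta\tau}^\eta e^{\pm i(\eta-\eta')D}\,\Theta(\eta')\,d\eta',\qquad Z=(iD)^{-1}(u_+-u_-).$$
Then $\p_\eta Z=u_++u_-$ and $\Box_\mk Z=-2\Theta$. On the segments we have $\pm\Im(\eta-\eta')\gtrsim|\eta-\eta'|$. At frequency $2^j$ the exponential is therefore convolution with a Schwartz kernel at scale $2^{-j}$, of size $\exp(-c\,2^j|\eta-\eta'|)$. The integration gains a factor $2^{-j}$. So \eqref{dyadic} gives
\begin{equation}\label{waveest}
\|Z\|_{\X_\nu}\cle\|\Theta\|_{\Y_\nu}\qquad\text{for }0<\nu<1.
\end{equation}

{\sc The gauge.} The one-form $\Upsilon_\nu=\p^\mu Z_{\mu\nu}$ solves $\Box_\mk\Upsilon=0$. Hence it is the sum of
$$\Upsilon^\pm=\tfrac12\big(\Upsilon\pm(iD)^{-1}\p_\eta\Upsilon\big),\qquad\text{which satisfy}\quad\p_\eta\Upsilon^\pm=\pm iD\Upsilon^\pm.$$
Define symmetric tensors $B^\pm$ by
$$B^\pm_{ij}=0,\qquad B^\pm_{0j}=\mp(iD)^{-1}\Upsilon^\pm_j,\qquad B^\pm_{00}=\pm(iD)^{-1}(\p_jB^\pm_{0j}-\Upsilon^\pm_0).$$
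They solve the wave equation, have divergence $\Upsilon^\pm$, and obey the same dyadic bounds as $Z$.

Let $h$ be the tensor whose trace reversal is $\check h=Z^{\mathrm{sym}}-B^+-B^-$. Then $\Box_\mk\check h=-2\Theta^{\mathrm{sym}}$ and $\p^\mu\check h_{\mu\nu}=-\p^\mu Z^{\mathrm{anti}}_{\mu\nu}$. Since
$$(G_\mk h)_{\mu\nu}=-\tfrac12\Box_\mk\check h_{\mu\nu}+\p_{(\mu}\p^\lambda\check h_{\nu)\lambda}-\tfrac12\mk_{\mu\nu}\p^\alpha\p^\beta\check h_{\alpha\beta},$$
the error consists of second derivatives of $Z^{\mathrm{anti}}$. Apply \eqref{waveest} to $\Theta^{\mathrm{anti}}$ with $\nu=\frac34$.
\end{proof}

\section{Repairing the Field Equations}

We look for a metric $g=g[a]+\gamma$, where $a$ and $\gamma$ are real and holomorphic on $\Omega_\tau$, and $\gamma$ is cubic. In any coordinates the Bianchi identity reads
\begin{equation}\label{bianchi}
\p_\mu\F^\mu_\nu=q_\nu,
\end{equation}
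where
$$\F^\mu_\nu=\sqrt{-\det g}\;g^{\mu\lambda}E(g)_{\lambda\nu},\qquad q_\nu=\tfrac12\sqrt{-\det g}\;E(g)^{\alpha\beta}\p_\nu g_{\alpha\beta}.$$

\subsection{The mass defect}
The error $E(g)$ may carry energy into the hole. Over a time $L^{3/2}$ this effect accumulates, so we keep track of it separately. In the coordinates $(t,x)$ define the flux
$$F(\gamma)=\int\p_i\zeta\;\F^i_0\,dx.$$
It involves only the shell $4\le r\le8$, where $g[a]$ is a fixed Schwarzschild metric. The cosmological term does not contribute. The linearization of $F$ at $\gamma=0$ has the form
$$F'[h]=F_0[h]+F_1[\p_th]+F_2[\p_t^2h],$$
where the $F_j$ are fixed functionals of tensors on the shell.

\begin{lem}\label{flux}
We have $F_0=0$ and $F_1[h_M]=8\pi$.
\end{lem}

\begin{proof}
Let $h$ be stationary, and cut it off outside the shell. By the linearization of \eqref{bianchi}, the linearized field $\F^i_0$ is divergence-free. It has compact support, so $F_0[h]=0$.

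Next, $v=t+r$ on the shell, so $F_1[h_M]=F'[vh_M]$. By the Vaidya solution, the linearized Einstein tensor of $vh_M$ is $2r^{-2}dv^2$. Its flux is $\int2r^{-2}\p_r\zeta\,dx=8\pi$.
\end{proof}

Put $Q[h]=F_1[h]+F_2[\p_th]$, so that $F'[h]=\p_tQ[h]$. Define the \emph{mass defect}
$$\mu(\gamma)=Q[\gamma]+\int_0^\eta\big(F(\gamma)-F'[\gamma]\big)\,a_0\,d\eta.$$
Then $\p_t\mu=F$. The integrand vanishes to second order in $\gamma$, and the path has length $O(L^{3/2})$. Hence, if $\gamma$ and $h$ are $O(L^{-5/3})$ in $\X_{1/4}$, then
\begin{equation}\label{mudiff}
\big|\mu(\gamma+h)-\mu(\gamma)-Q[h]\big|\cle L^{-1/6}\|h\|_{\X_{1/4}}.
\end{equation}

\begin{defn}
The \emph{defect} of $(a,\gamma)$ on $\Omega_\tau$ is
$$\dd=\|E(g)\|_{\Y_{1/4}}+\sup_{\Omega_\tau}|\mu(\gamma)|.$$
The pair is \emph{admissible} if $\|a-a_0\|_*\le L^{-3/4}$, $\|\gamma\|_{\X_{1/4}}\le L^{-5/3}$ and $\dd\le L^{-5/3}$.
\end{defn}

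If the first two bounds hold up to a constant factor, then $g$ and $g^{-1}$ are bounded in $\X_0$, and
\begin{equation}\label{close}
\|g-g_F\|_{\X_{1/2}}\cle1,\qquad\|\p_t(g-g_F)\|_{s,1/2}\cle L^{-3/2}.
\end{equation}

\subsection{The correction between the holes}
The first correction improves the decay of the error in $r$.

\begin{prop}\label{step1}
Let $(a,\gamma)$ be admissible, with defect $\dd$. There are $\alpha$ and $h_1$ on $\Omega_\tau$ such that
$$\|\alpha\|_*\cle L^{3/4}\dd,\qquad\|h_1\|_{\X_{1/4}}\cle\dd,\qquad\|E(g[a+\alpha]+\gamma+h_1)\|_{\Y_{3/4}}\cle\dd.$$
\end{prop}

\begin{proof}
We use the coordinates $(\eta,x)$, in which $g_F=a_0^2\mk$. This multiplies components by powers of $a_0$ and changes the norms only by constant factors. A prime on $a_0$ denotes $\p_\eta$. We put $f=E(g)$, and we write $O_\nu$ for any term whose $\Y_\nu$ norm is $O(\dd)$.

{\sc A conserved source.} By \eqref{close} we have
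\begin{gather*}
\zeta\F^\mu_\nu=a_0^2\,\zeta\,\mk^{\mu\lambda}f_{\lambda\nu}+O_{3/4},\qquad\zeta q_j=O_{7/4},\\
\zeta q_0=\frac{a_0'}{a_0}\,\zeta\F^\lambda_\lambda+L^{-3/2}O_{3/4}=O_{7/4}.
\end{gather*}
The last equality uses $L^{-3/2}\cle r^{-3/2}$.

Fix a radial bump function $\varphi$ of integral one, supported in the shell. Define on the whole torus
$$\widetilde\Theta^\mu_\nu=\zeta\F^\mu_\nu-\delta^\mu_0\delta^0_\nu\,a_0\,\mu(\gamma)\,\varphi,\qquad J_\nu=\p_\mu\widetilde\Theta^\mu_\nu.$$
By \eqref{bianchi} and $\p_t\mu=F$,
$$J_\nu=\zeta q_\nu+\p_i\zeta\,\F^i_\nu-\delta^0_\nu\big(a_0^2F+a_0'\mu(\gamma)\big)\varphi=O_{7/4}.$$
Cubic symmetry gives $\bar J_j=0$. In the present coordinates $\int\p_i\zeta\,\F^i_0\,dx=a_0^2F$, so the flux cancels from the mean of $J_0$. Thus
\begin{equation}\label{Jmean}
\bar J_0=\frac{a_0'}{a_0}\,\overline{\widetilde\Theta^\lambda_\lambda}+O(L^{-17/4}\dd)=O(L^{-15/4}\dd).
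\end{equation}
In particular $J-\bar J=O_{7/4}$. Set
$$\Theta^\mu_\nu=\widetilde\Theta^\mu_\nu-\delta^\mu_i\,\p_i\Delta^{-1}(J_\nu-\bar J_\nu),$$
and lower the index with $\mk$. By Lemma \ref{divsolve},
\begin{equation}\label{Theta}
\Theta=a_0^2\,\zeta f+O_{3/4},\qquad\p^\mu\Theta_{\mu\nu}=\bar J_\nu.
\end{equation}
Moreover $\Theta$ and $\widetilde\Theta$ have the same mean.

{\sc The mean of the source.} Cubic symmetry allows us to write
$$a_0^{-2}\bar\Theta=\rho_1dt^2+p_1a_0^2dx^2,\qquad|\rho_1|+|p_1|\cle L^{-9/4}\dd.$$
Equations \eqref{Jmean} and \eqref{Theta} give $-\p_\eta(a_0^4\rho_1)=a_0^3a_0'(3p_1-\rho_1)+O(L^{-17/4}\dd)$. Equivalently,
\begin{equation}\label{meancons}
\p_t(a_0^3\rho_1)+3a_0^2\dot a_0\,p_1=O(L^{-17/4}\dd).
\end{equation}

Let $\delta\rho$ and $\delta p$ be the linearizations of $\rho[\cdot]$ and $p[\cdot]$ at $a_0$, in the direction $\alpha$. We solve the linear second order equation $\delta p=-p_1$. At $\eta=0$ we prescribe
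$$\dot\alpha=\frac{\dot a_0}{a_0}\alpha,\qquad\delta\rho=24\pi a_0^{-4}L^{-3}\alpha=-\rho_1.$$
In the variable $L^{-3/2}\eta$ this equation has bounded coefficients on a bounded convex domain. So $\|\alpha\|_*\cle L^{3/4}\dd$.

By \eqref{conserv} and $\mathcal H[a_0]=0$, the pair $(\delta\rho,\delta p)$ satisfies \eqref{meancons} with zero right side. Adding the two identities and integrating gives $\delta\rho+\rho_1=O(L^{-11/4}\dd)$. The error made by linearizing is $O(L^{-3}L^{-3/4}\|\alpha\|_*)=O(L^{-3}\dd)$. Therefore
$$\mathcal H[a+\alpha]-\mathcal H[a]=-a_0^{-2}\bar\Theta+O_{3/4}.$$

At each time, $E(g[a]+\gamma)-\mathcal H[a]$ is a holomorphic function of the three numbers $(a,L^{3/2}\dot a,L^3\ddot a)$ on a domain of fixed size. By Lemma \ref{residual}, its norm in $C^s_{11/4}$ is
$$O\big(L^{-5/4}+L^{1/2}\|\gamma\|_{\X_{1/4}}\big)=O(L^{-7/6}).$$
By Cauchy's estimate, adding $\alpha$ changes it by $O(L^{-7/6}L^{3/4}\dd)$. We conclude that
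\begin{equation}\label{meanstep}
E(g[a+\alpha]+\gamma)=f-a_0^{-2}\bar\Theta+O_{3/4}.
\end{equation}

{\sc The rest of the source.} By \eqref{Theta}, the tensor $\bar\Theta-\Theta$ is conserved and has zero mean, and its antisymmetric part is $O_{3/4}$. Proposition \ref{outersolve} gives $h$ with
$$\|h\|_{\X_{1/4}}\cle\dd,\qquad G_\mk h=\bar\Theta-a_0^2\zeta f+O_{3/4}.$$
Put $h_1=\zeta h$. The operator $E'(g_F)$ differs from $a_0^{-2}G_\mk$ by terms $O(L^{-3/2})\p+O(L^{-3})$, which map $\X_{1/4}$ to $\Y_{3/4}$. Compactly supported terms of size $\dd$ are also $O_{3/4}$. So \eqref{product} and \eqref{close} give
$$E'(g[a+\alpha]+\gamma)h_1=a_0^{-2}\bar\Theta-f+O_{3/4}.$$
The quadratic remainder is $O(L^{1/4}\dd^2)$ in $\Y_{3/4}$. Adding \eqref{meanstep} completes the proof.
\end{proof}

\subsection{The correction near the hole}
The remaining error is concentrated at bounded $r$, where a stationary correction removes most of it.

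\begin{prop}\label{step2}
There is a constant $\sigma$, independent of $L$, with the following property. In the setting of Proposition \ref{step1}, there is $h_2$ on $\Omega_{\tau-\sigma}$ with $\|h_2\|_{\X_{1/4}}\cle\dd$ such that $(a+\alpha,\gamma+h_1+h_2)$ has defect at most $\dd/2$ on $\Omega_{\tau-\sigma}$.
\end{prop}

\begin{proof}
Put $g_1=g[a+\alpha]+\gamma+h_1$ and $f_1=E(g_1)$. At each time we use the operators of Section \ref{inner} with parameter $a_0$, and we omit the subscript. Let $R\ge100$. We write $\kappa$ for any quantity bounded by $C_R(\sigma^{-1}+L^{-1/6})$, where $C_R$ may depend on $R$. The order of choices is $R$, then $\sigma$, then $L$, so we may assume $\kappa\le1$.

On $r\le2R$, the metric $g_1$ differs from the frozen metric $\hat g_{a_0}$ by $\kappa$, and its first two time derivatives have size $\kappa$. Cauchy's estimate gives $\p_tf_1=O(\dd/\sigma)$ on $\Omega_{\tau-\sigma}$. Since $\div_{g_1}f_1=0$, the stationary divergence of $f_1$ has size $\kappa\dd$ on $r\le2R$. As $\|f_1\|_{s,11/4}\cle\dd$, we obtain
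$$\|\chi_Rf_1\|_{s,5/2}\cle\dd\ \text{ on }\Omega_\tau,\qquad\|\div(\chi_Rf_1)\|_{s-1,7/2}\cle(R^{-1/4}+\kappa)\dd\ \text{ on }\Omega_{\tau-\sigma}.$$

On $\Omega_\tau$ define
$$\tilde h=-S(\chi_Rf_1)+m(\eta)\,h_M,\qquad h_2=\chi_R\tilde h.$$
By Lemma \ref{flux} we can choose $m$ so that
$$\mu(\gamma)+Q[h_1]+F_1[\tilde h]=0.$$
Then $\|\tilde h\|_{s+2,1/2}\cle\dd$. On $\Omega_{\tau-\sigma}$ the time derivatives of $\tilde h$ are $O(\dd/\sigma)$ in the same norm. Hence $\|h_2\|_{\X_{1/4}}\cle\dd$, and \eqref{mudiff} shows that the new mass defect has size $\kappa\dd$.

Up to terms of size $\kappa\dd$ in $\Y_{1/4}$, we have
$$E(g_1+h_2)=f_1+G(\chi_R\tilde h)=(1-\chi_R^2)f_1+\chi_R\big(G\tilde h+\chi_Rf_1\big)+[G,\chi_R]\tilde h.$$
We estimate the three terms in $C^s_{9/4}$. The first is $O(R^{-1/2}\dd)$. The second is $O((R^{-1/4}+\kappa)\dd)$, by Proposition \ref{innersolve} and $Gh_M=0$. The third is $O(R^{-1/4}\dd)$. So the new defect is $O((R^{-1/4}+\kappa)\dd)$, which is at most $\dd/2$ for suitable choices.
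\end{proof}

\subsection{The iteration}
\begin{thm}\label{accurate}
There is $c>0$ such that for all large $L$ there is a real pair $(a,\gamma)$ on $\Omega_{\tau_1L^{3/2}}$ with
$$\|a-a_0\|_*\cle L^{-1},\qquad\|\gamma\|_{\X_{1/4}}\cle L^{-7/4},\qquad\|E(g[a]+\gamma)\|_{\Y_{1/4}}\cle e^{-cL^{3/2}}.$$
\end{thm}

\begin{proof}
Start with $(a_0,0)$ on $\Omega_{\tau_2L^{3/2}}$. Its mass defect is zero, and Lemma \ref{residual} gives $\dd\cle L^{-7/4}$. Apply Propositions \ref{step1} and \ref{step2} repeatedly. The defects decrease geometrically, so the changes in $\gamma$ add up to $O(L^{-7/4})$ and the changes in $a$ add up to $O(L^{-1})$. Hence every pair is admissible. There is room for $\lfloor(\tau_2-\tau_1)L^{3/2}/\sigma\rfloor$ steps.
\end{proof}

From now on all variables are real. We work on $\Sigma=\{x\in\T\ |\ r\ge r_0\}$ and on a real interval $|\eta|\le\frac12(\tau_0+\tau_1)L^{3/2}$. By Cauchy's estimate, each time derivative of $a-a_0$, of $\gamma$ and of the error gains a factor $L^{-3/2}$ there.

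The metric $g[a]+\gamma$ is defined slightly beyond $r=r_0$. Mollify it in $x$ at scale $e^{-cL^{3/2}}$, and call the result $\tilde g$. This metric is smooth and is bounded in $C^{k+4}$ uniformly in $L$. It satisfies
\begin{equation}\label{tildeg}
\|\tilde g-g[a]-\gamma\|_{C^{k+3}}+\|E(\tilde g)\|_{C^{k+1}}\cle e^{-cL^{3/2}}.
\end{equation}

\section{Repairing the Constraints}\label{constraints}

Let $(g_0,K_0)$ be the data induced by $\tilde g$ on the first slice of the interval $I$. The constraint map is
$$\mathcal C(g,K)=\big(R(g)-|K|^2+(\tr K)^2-2\Lambda L^{-3},\ \div K-d\tr K\big).$$
It is smooth from a neighborhood of $(g_0,K_0)$ in $H^k\times H^{k-1}$ to $H^{k-2}\times H^{k-2}$, with all spaces taken over $\Sigma$. No condition is imposed on $\p\Sigma$, and this removes the cokernel. We argue by duality, in the spirit of \cite{CS}.

\begin{prop}\label{data}
The equation $\mathcal C=0$ has a smooth solution within distance $\exp(-\frac23cL^{3/2})$ of $(g_0,K_0)$ in $H^k\times H^{k-1}$.
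\end{prop}

\begin{proof}
{\sc A right inverse.} We claim that the linearization $\mathcal C'$ at $(g_0,K_0)$ has a right inverse of norm at most $e^{CL}$. Extend the data over the hole with uniform bounds. By duality it suffices to prove
\begin{equation}\label{dual}
\|(N,Y)\|_{H^{2-k}}\le e^{CL}\|\mathcal C'^*(N,Y)\|_{H^{-k}\times H^{1-k}}
\end{equation}
for functions $N$ and vector fields $Y$ in $H^{2-k}(\T)$ which are supported in $\Sigma$.

Put $Z=(N,\nabla N,Y,\nabla Y)$. The first component of $\mathcal C'^*(N,Y)$ is $\nabla^2N-(\Delta_{g_0}N)g_0$ plus terms algebraic in $Z$. The second is $(\div Y)g_0-\nabla_{(i}Y_{j)}$ plus a multiple of $N$. We can solve these for $\nabla^2N$ and $\nabla_{(i}Y_{j)}$. The derivative of the latter determines $\nabla^2Y$ up to curvature terms. Thus
\begin{equation}\label{prolong}
\p_iZ=B_iZ+\Xi_i,\qquad\|B\|_{C^k}\cle1,\qquad\|\Xi\|_{H^{-k}}\cle\|\mathcal C'^*(N,Y)\|_{H^{-k}\times H^{1-k}}.
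\end{equation}

Let $\phi$ be a bump function supported in the unit ball, and put $Z_y=\phi\,Z(\cdot+y)$. Then $Z_0=0$. Along the segment from $0$ to $y$, equation \eqref{prolong} is a linear ordinary differential equation for $Z_y$ in $H^{-k}$. Gronwall's inequality gives $\|Z_y\|_{H^{-k}}\cle e^{C|y|}\|\Xi\|_{H^{-k}}$. Summing over $O(L^3)$ translates gives $\|Z\|_{H^{-k}}\le e^{CL}\|\Xi\|_{H^{-k}}$, with a larger $C$. Now \eqref{prolong} bounds $Z$ in $H^{1-k}$, and \eqref{dual} follows.

{\sc The nonlinear equation.} By \eqref{tildeg}, $\mathcal C(g_0,K_0)$ has norm $O(L^{3/2}e^{-cL^{3/2}})$. The contraction principle gives a solution within distance $\exp(-\frac34cL^{3/2})$, and the linearization at this solution is still surjective.

{\sc Smoothness.} Fix $L$, and approximate the solution by smooth pairs $(g_j,K_j)$. Correct these by
$$(\phi g_j,\mathcal L_jY)+e,$$
where $\mathcal L_j$ is the conformal Killing operator of $g_j$. Here $\phi,Y\in H^k$ vanish on $\p\Sigma$, and $e$ lies in a fixed finite-dimensional space of smooth pairs. In $(\phi,Y)$ the linearized equation is a strongly elliptic Dirichlet problem, so it is Fredholm. By surjectivity and density we can choose the space of $e$ to account for its cokernel. For large $j$ the implicit function theorem gives solutions with corrections tending to zero. They are smooth by elliptic regularity.
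\end{proof}

\section{The Evolution Equations}

We write $g=\tilde g+h$ and solve the reduced equations
\begin{equation}\label{reduced}
\Ric(g)-\Lambda L^{-3}g-\nabla_{(\mu}\Upsilon_{\nu)}=0,\qquad\Upsilon^\nu=g^{\alpha\beta}\big(\Gamma(g)-\Gamma(\tilde g)\big)^\nu_{\alpha\beta}.
\end{equation}
This is a quasilinear wave equation for $h$, with a source of the size of $E(\tilde g)$. About a Ricci-flat background its linearization is $-\frac12\Delta_L$. The boundary $r=r_0$ is spacelike, and causal curves only leave through it. So no boundary condition is needed, and the usual energy estimates hold with constants independent of $L$.

For a ball $B$, let $|u(t)|_B$ be the norm of $(u,\p_tu)(t)$ in $H^k\times H^{k-1}$ over $B\cap\{r\ge r_0\}$. Let $|u(t)|_{\mathrm{ul}}$ be its supremum over unit balls.

The usual estimate allows growth like $e^{Ct}$. Together with \eqref{tildeg}, this already gives Theorem \ref{MAIN} on a short interval independent of $\e$. To reach the whole of $I$ we must replace $C$ by an arbitrarily small rate.

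\subsection{Subexponential growth on the Schwarzschild metric}
In this subsection the background is $\hat g_a$ with $a\in[1,a_*]$, and $K_\lambda$ denotes constants depending on $\lambda>0$. They can be chosen independently of $a$, because these metrics are related by radial diffeomorphisms with uniformly bounded derivatives.

\begin{lem}\label{defectlem}
Let $t_*$ be large. Let $u_j$ be smooth tensors on $[0,t_*]\times\{r\ge r_0\}$ which converge weakly to $u$ in $H^k_{\mathrm{loc}}$. Suppose that
$$\big(\Delta_L+c_j^{\alpha\beta}\p_\alpha\p_\beta\big)u_j\to0\ \text{ in }H^{k-1}_{\mathrm{loc}},$$
where the real scalar coefficients $c_j$ tend to zero in $H^k_{\mathrm{loc}}$. Let $B$ be a ball, and let $B'$ be obtained by increasing its radius by a suitable fixed multiple of $t_*$. Then
$$\limsup|u_j(t_*)|_B\cle\sup_{t\le t_*}|u(t)|_{B'}+K_\lambda e^{\lambda t_*}\limsup|u_j(0)|_{B'},$$
with constants independent of $t_*$ and $B$.
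\end{lem}

\begin{proof}
Pass to a subsequence. Let $\mathcal M$ be the matrix-valued microlocal defect measure of $u_j-u$ in $H^k$, on the region $r>r_0$; see \cite{Ge} and, for systems, \cite{BuL}. Since $\Delta_L(u_j-u)\to0$ in $H^{k-2}_{\mathrm{loc}}$, this measure is supported on null covectors.

Let $P$ be a compactly supported self-adjoint pseudodifferential operator of order $2k-1$. Its symbol $\mathsf p$ is a Hermitian form on symmetric two-tensors. The operator $i(P\Delta_L-\Delta_L^*P)$ has order $2k$. Up to a constant factor, its principal symbol is the covariant derivative $\nabla\mathsf p$ along the geodesic flow, taken with the Levi-Civita connection; compare \cite{Hres}.

The quadratic form of this operator at $u_j$ is a multiple of $\Im\langle\Delta_Lu_j,Pu_j\rangle$. It tends to zero. Indeed, the commutator estimates of Calder\'on \cite{Ca} and of Kato and Ponce \cite{KP} give
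$$\big|\Im\langle c_j\p^2u_j,Pu_j\rangle\big|\cle_P\|c_j\|_{H^k}\|u_j\|_{H^k}^2.$$
The form vanishes at $u$, which is a limit in $H^k_{\mathrm{loc}}$ of smooth solutions of $\Delta_Lu=0$. Hence
$$\int\langle\nabla\mathsf p,d\mathcal M\rangle=0.$$

Take $\mathsf p$ to be a function of $t$ times a form which is parallel along the rays, treating the two halves of the light cone separately. At the later time let this form be $|\xi|^{2k-1}$ times the Euclidean one, cut off in space. Since $t$ changes along a ray at a rate comparable to $|\xi|$, we find that the mass of $\mathcal M$ is transported along rays. It grows by at most a constant times
$$\big(|\xi(t)|/|\xi(0)|\big)^{2k-1}\,|\Pi|^2,$$
where $\Pi$ is parallel transport of symmetric two-tensors. By Lemma \ref{rays}, this factor is at most $K_\lambda^2e^{2\lambda t_*}$.

Fix $r_1\in(r_0,2)$. Causal curves spend at most some fixed time $t_0$ in $r_0\le r\le r_1$, and they never return from there to $r>r_1$. So the energy estimate bounds $|u_j(t_*)|_B$, up to $o(1)$, by the $H^k$ norm of $u_j$ on the window
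$$t_*-t_0-1\le t\le t_*-t_0,\qquad r\ge r_1,$$
over a bounded enlargement of $B$. In the limit, the square of this norm is bounded by the contribution of $u$ plus the mass of $\mathcal M$. Transport this mass backwards to the window $1\le t\le2$; the rays stay in $r\ge r_1$. There it is $O(\limsup|u_j(0)|_{B'}^2)$, again by the energy estimate.
\end{proof}

\begin{prop}\label{semigroup}
Let $\mathcal U(t)$ be the solution operator of $\Delta_Lu=0$ on $H^k\times H^{k-1}$ over $\{r\ge r_0\}$. Then $\|\mathcal U(t)\|\le K_\lambda e^{\lambda t}$ for every $\lambda>0$.
\end{prop}

\begin{proof}
Fix a large $t$. Let $w_j$ be smooth data of norm at most one which converge weakly to zero. Split them as $\chi_Rw_j+(1-\chi_R)w_j$, with $R$ large depending on $t$. Lemma \ref{defectlem}, with $u=0$, bounds the limit superior of the norm of the first part at time $t$ by $K_\lambda e^{\lambda t}$. The second part evolves where the coefficients are almost constant, so it has norm $O(1+t)$.

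Thus the essential norm of $\mathcal U(t)$ is at most $K_\lambda e^{\lambda t}$. As $\lambda$ is arbitrary, the essential spectral radius of $\mathcal U(1)$ is at most one.

Suppose the spectral radius were larger than one. Then $\mathcal U(1)$ would have an isolated eigenvalue of finite multiplicity outside the unit disc. Its spectral subspace would contain a solution $e^{zt}h(x)$ with $\Re z>0$ and $h\in H^k$. Project $h$ to a fixed degree $l$, which reduces the equation to an ordinary differential system in $r$. The non-smooth solutions at $r=2$ behave like $(r-2)^{j-4z}$ with integers $j\le2$, up to logarithms, and they are not in $H^k$. Square integrability at infinity selects the outgoing solutions. This contradicts Theorem \ref{HHV}.
\end{proof}

\subsection{The nonlinear estimate}
\begin{prop}\label{nonlinear}
For each $\lambda>0$ there are $t_*$, $\delta$ and $L_0$ with the following property. Let $L\ge L_0$ and $0<N\le\delta$. Suppose that $h$ is a smooth solution of \eqref{reduced} up to a time $t'$ in our interval, and that
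$$|h(t')|_{\mathrm{ul}}\le N,\qquad\|E(\tilde g)\|_{C^{k+1}}\le\delta N.$$
Then $h$ exists up to time $t'+t_*$, it is $O_\lambda(N)$ in between, and
$$|h(t'+t_*)|_{\mathrm{ul}}\le e^{2\lambda t_*}N.$$
\end{prop}

\begin{proof}
For fixed $t_*$ and small $\delta$, existence and the bound $O(e^{Ct_*}N)$ follow from the usual energy estimate. Suppose the last inequality fails along sequences $\delta_j\to0$ and $L_j\to\infty$, on unit balls $B_j$. Shift $t'_j$ to zero and put $u_j=h_j/N_j$. After passing to a subsequence, $a_0(t_j')$ converges to some $a$, and one of two cases occurs.

{\sc The balls stay at bounded distance from the hole.} By Theorem \ref{accurate} and \eqref{tildeg}, the metrics $\tilde g$ converge to $\hat g_a$ in $C^{k+2}$ on compact sets. Also $h_j\to0$ in $H^k_{\mathrm{loc}}$, and the source divided by $N_j$ tends to zero. So a subsequence of $u_j$ satisfies the hypotheses of Lemma \ref{defectlem} on the relevant bounded region, with $c_j=(\tilde g+h_j)^{-1}-\hat g_a^{-1}$.

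On balls of radius $O(t_*)$, the initial data of $u_j$ and of the limit $u$ have norm $O(t_*^{3/2})$. Proposition \ref{semigroup} and finite speed of propagation bound $u$. Lemma \ref{defectlem} then gives
$$\limsup|u_j(t_*)|_{B_j}\cle K_\lambda\,t_*^{3/2}e^{\lambda t_*}.$$

{\sc The balls move away from the hole.} After translation, the metrics converge to $-dt^2+a^2dx^2$, and the lower order coefficients tend to zero. The flat energy estimate gives $\limsup|u_j(t_*)|_{B_j}\cle t_*^{5/2}$.

In both cases the constants do not depend on $t_*$. So we reach a contradiction if $t_*$ was chosen large enough in terms of $\lambda$.
\end{proof}

\subsection{The proof of Theorem \ref{MAIN}}
Take the data of Proposition \ref{data}. On the first slice give $g$ the lapse and shift of $\tilde g$, and choose $\p_th_{0\nu}$ so that $\Upsilon=0$. Then initially
$$|h|_{\mathrm{ul}}\le N_0:=\exp(-\tfrac12cL^{3/2}).$$
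By \eqref{tildeg}, $\|E(\tilde g)\|_{C^{k+1}}/N_0\to0$ as $L\to\infty$.

The time interval has length $|I|L^{3/2}$. Choose $\lambda$ with $2\lambda|I|<c/4$. Apply Proposition \ref{nonlinear} repeatedly, with $N=e^{2\lambda jt_*}N_0$ at the $j$-th step. We obtain a smooth solution on the whole interval with
\begin{equation}\label{hsmall}
|h(t)|_{\mathrm{ul}}\cle\exp(-\tfrac14cL^{3/2}).
\end{equation}
By Sobolev embedding and the equation, the same bound holds for all space-time derivatives of $h$ up to order $\ell$.

The one-form $\Upsilon$ satisfies a homogeneous wave equation. Its Cauchy data vanish, because the constraints hold. So $\Upsilon=0$ and $E(g)=0$. Undoing the scaling gives a periodic vacuum metric $g_\e$ on $I\times M_\e$.

It remains to check the three properties. By \eqref{tildeg} and \eqref{hsmall}, the metric $g$ differs from $g[a]+\gamma$ by an exponentially small amount.

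Near $r=r_0$ the metric is therefore $C^1$-close to Schwarzschild. There $dr$ is timelike, $r$ decreases towards the future, and the spheres are trapped. The slices are spacelike everywhere, and past-directed causal curves cannot reach $r=r_0$. This proves (1).

By Theorem \ref{accurate} and $r\cle L$, we have
$$g[a]+\gamma-g_F=O(r^{-1})+O(L^{-1})+O(L^{-7/4}r^{-1/4})=O(r^{-1}).$$
Each $x$-derivative gains a factor $r^{-1}$, and each $t$-derivative gains a factor $L^{-3/2}$. Since $r=d/\e^3$, $\p_X=\e^{-3}\p_x$ and $\p_T=L^{3/2}\p_t$, this is the ordinary limit (2).

Finally, consider a compact set in the scaled coordinates around $T_0$. There
$$g[a]-\hat g_{a}=O(L^{-3}),\qquad a-A(T_0)=O(L^{-1}),\qquad\gamma=O(L^{-7/4}),$$
together with derivatives. As $L^{-1}=\e^2$, this is the scaled limit (3).\qed

\appendix
\section{On Null Geodesics of the Schwarzschild Metric}

\begin{lem}\label{rays}
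Let $k\ge3$ and $\lambda>0$. Consider a null geodesic of $\hat g_a$ which stays in $r\ge r_0$ during a time interval $[0,t]$. Let $\xi$ be its parallel tangent, and let $\Pi$ be parallel transport of symmetric two-tensors along it. In Euclidean norms,
$$\big(|\xi(t)|/|\xi(0)|\big)^{k-1/2}\,|\Pi|\le K_\lambda e^{\lambda t}.$$
\end{lem}

\begin{proof}
Let $\Phi_t(z)$ be the logarithm of the left side, where $z$ is the initial position and direction. It is subadditive along the flow, and $|\Phi_t|\cle t$.

Let $\mathcal K$ be the compact set of rays on which $r$ is constant. These are the circular orbits at $r=3$ and the generators of the horizon. Each is an orbit of a Killing field $Z$ whose flow preserves Euclidean norms. Relative to this flow, parallel transport is $\exp(-t\nabla Z)$.
\begin{itemize}
\item On a circular orbit, $\xi$ is a constant multiple of $Z$, and $\nabla Z$ annihilates this null vector. So $\nabla Z$ is the sum of a rotation and a null rotation, and $\Pi$ grows at most polynomially.
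\item On the horizon, $Z=\p_t$ and $\nabla Z$ is a boost with eigenvalues $\pm\frac14$. So $|\xi|$ decays like $e^{-t/4}$, while $|\Pi|\cle e^{t/2}$. The product is bounded since $k\ge3$.
\end{itemize}
Hence we can fix $t_1$ such that $\Phi_{t_1}<\frac12\lambda t_1$ on $\mathcal K$. The same inequality holds for large $r$, where the connection coefficients are small. So the set $\mathcal N=\{\Phi_{t_1}\ge\frac12\lambda t_1\}$ is compact and disjoint from $\mathcal K$.

We claim that the fraction of $[0,t]$ which a ray spends in $\mathcal N$ tends to zero as $t\to\infty$, uniformly over rays. Otherwise a limit of time averages would be a finite invariant measure giving positive mass to $\mathcal N$. By Poincar\'e recurrence, $\mathcal N$ would contain a recurrent point. But along a null geodesic outside $\mathcal K$, the function $r$ has at most one turning point and is strictly monotone on either side of it. Such a geodesic is not recurrent, which proves the claim.

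Divide $[0,t]$ into blocks of length $t_1$ and average over the position of the first block. Subadditivity gives
$$\Phi_t(z)\le\frac1{t_1}\int_0^{t-t_1}\Phi_{t_1}(z(t'))\,dt'+O(t_1).$$
By the claim, the right side is at most $\lambda t$ plus a constant depending on $\lambda$.
\end{proof}

\end{document}
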